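\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\term}[1]{\textbf{\textit{#1}}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Hodge theory of convex sets]{Hodge theory of convex sets and the Singer conjecture for convex projective manifolds}
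\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to every convex body Hilbert spaces of harmonic forms which satisfy Poincar\'e duality, the hard Lefschetz theorem and the Hodge--Riemann relations, with a spectral gap depending only on the dimension. The body need not be rational, polyhedral or smooth. For a polytope, the dimensions of these spaces are Stanley's toric $h$-numbers, and we deduce that the toric $g$-vector is lower semicontinuous in the Hausdorff metric. The underlying estimate also proves the Singer conjecture, and the Hopf--Thurston conjecture on the sign of the Euler characteristic, for all closed properly convex real projective manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the theorems of Atiyah, Guillemin--Sternberg and Delzant, a compact symplectic toric manifold is encoded by a convex polytope which is rational, simple and regular. Ratiu and Zung \cite{RZ} asked what role the other polytopes play in symplectic geometry. They realized every simple polytope, after a lifting, as the momentum image of a presymplectic toric manifold. Other models are due to Prato \cite{Prato} and Battaglia--Zaffran \cite{BZ}.

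A main reason to want such spaces is their Hodge theory. For a rational polytope, the even intersection Betti numbers of the toric variety form Stanley's \term{toric $h$-vector} \cite{Stanley}, and the hard Lefschetz theorem makes the differences $g_k=h_k-h_{k-1}$ non-negative up to the middle degree. For irrational polytopes, a combinatorial substitute for intersection cohomology was built in \cite{BBFK,BL}. Karu \cite{Karu} proved its hard Lefschetz theorem by reduction to McMullen's theorem on simple polytopes \cite{McMullen}. At the opposite extreme, Bernig, Kotrbat\'y and Wannerer \cite{BKW} proved hard Lefschetz and Hodge--Riemann theorems for valuations, with smooth positively curved reference bodies.

Here we show that Hodge theory requires convexity alone. The main results are the following.

$\bullet$ (Theorem \ref{thm:Hodge}) \textit{Every open convex set in $\R^n$ which contains no line carries a canonical $L^2$ cohomology $H^{p,q}$. It vanishes for $p\ne q$, and it satisfies Poincar\'e duality, the hard Lefschetz theorem and the Hodge--Riemann relations. The non-zero spectrum of the Laplacian is bounded below by $1/(4n+4)$.}

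$\bullet$ (Theorems \ref{thm:lsc} and \ref{thm:polytope}, Corollaries \ref{cor:proj} and \ref{cor:lsc}) \textit{The toric $g$-numbers of polytopes extend to projective invariants of all convex bodies, with values in $\mathbb{N}\cup\{\infty\}$, which are lower semicontinuous in the Hausdorff metric.}

$\bullet$ (Theorem \ref{thm:Singer}) \textit{The $L^2$-Betti numbers of a closed properly convex real projective $n$-manifold $M$ vanish in all degrees other than $n/2$. If $n$ is even, then $(-1)^{n/2}\chi(M)\ge0$.}

The lower semicontinuity of face numbers is classical \cite{EGK}. It says nothing directly about the $g$-numbers, which are signed sums of flag numbers. The closest results we know concern Kalai's conjecture that $g_k$ tends to infinity along polytopes converging to a smooth body. This was proved by Adiprasito--Nevo--Samper \cite{ANS} and Adiprasito--Nevo \cite{AN}; see also \cite{Hakavuori}.

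The third statement is predicted for all closed aspherical manifolds by the conjectures of Singer and Hopf--Thurston. The classical known cases include locally symmetric spaces, $3$-manifolds, sufficiently pinched negatively curved manifolds and K\"ahler hyperbolic manifolds; see \cite[Chapter 11]{Luck} and \cite{GromovKH}. Convex projective manifolds include all real hyperbolic manifolds and many manifolds which are not locally symmetric \cite{Benoist}, among them Gromov--Thurston manifolds in every dimension $n\ge4$ \cite{Kapovich}. To our knowledge neither conjecture was known for this class.

The proofs rest on the fact that one Hilbert complex on a convex set $\Omega$ comes from two K\"ahler manifolds. It is the invariant de Rham complex of a space with action-angle coordinates and momentum image $\Omega$, and this gives the Lefschetz theorem. It is also the invariant Dolbeault complex of the tube $\Omega+i\R^n$, and this gives the vanishing theorem and the spectral gap.

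Several ingredients are borrowed. K\"ahler metrics over convex sets were used by Gromov \cite{GromovCS}, and complete ones by Wang \cite{Wang}, to prove the Alexandrov--Fenchel inequality. The two K\"ahler manifolds form a semi-flat mirror pair, whose two Lefschetz actions were studied by Leung \cite{Leung}. Vanishing theorems of Kodaira--Nakano type on compact Hessian manifolds are due to Shima \cite{Shima}. The derivation of a spectral gap from a potential with bounded gradient is due to Donnelly--Fefferman \cite{DF}; see also \cite{GromovKH}. Our computation near a face of a polytope follows the pattern of Zucker's work \cite{Zucker}.

Section \ref{sec:Hodge} develops the Hodge theory. Section \ref{sec:bodies} treats convex bodies and polytopes, and Section \ref{sec:projective} treats convex projective manifolds. Section \ref{sec:remarks} collects some comments and open questions.

\section{Hodge theory of convex domains}\label{sec:Hodge}

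\subsection{The canonical metric}\hfill

Let $V=\R^n$. A \term{convex domain} is a non-empty open convex set $\Omega\subset V$ which contains no affine line. A \term{convex body} is the closure of a bounded convex domain. Anything defined for domains is defined for a body through its interior.

For $x\in\Omega$ and $\xi\in V^*$ put
$$
N_x(\xi)=\sup_{y\in\Omega}\langle\xi,y-x\rangle,\qquad Z_x=\{\xi\mid N_x(\xi)\le1\}.
$$
The polar set $Z_x$ is compact and convex, with non-empty interior. It defines a norm on $V$:
\begin{equation}\label{eq:norm}
\|v\|_x=\max_{\xi\in Z_x}|\langle\xi,v\rangle|
=\inf\{t^{-1}\mid t>0,\ x\pm tv\in\Omega\}
=\sup_\ell\frac{|d\ell(v)|}{\ell(x)},
\end{equation}
where $\ell$ runs over the affine functions positive on $\Omega$. For a polyhedron it suffices to use the functions which define the facets. Set
$$
u(x)=\log\int_{V^*}e^{-N_x(\xi)}\,d\xi,\qquad G=\sum_{j,k}u_{jk}\,dx_j\,dx_k,
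$$
where $u_{jk}=\partial^2u/\partial x_j\partial x_k$. For a cone, $e^u$ is the Koszul--Vinberg characteristic function. In general $u$ is, up to normalization, the universal barrier of Nesterov and Nemirovskii \cite{NN}. The following properties are well known.

\begin{lemma}\label{lem:metric}
The function $u$ is smooth, and $G$ is a complete Riemannian metric with
$$
|du|_G^2\le n+1,\qquad 4^{-n-1}\|v\|_x^2\le G_x(v,v)\le(n+2)^2\|v\|_x^2 .
$$
If convex bodies $K_j$ converge to a convex body $K$ in the Hausdorff metric, then $u_{K_j}\to u_K$ with all derivatives, uniformly on compact subsets of $\inte K$.
\end{lemma}

\begin{proof}
We have $N_x(\xi)\ge\operatorname{dist}(x,\partial\Omega)|\xi|$. Smoothness and the last assertion therefore follow by dominated convergence.

Fix $v\in V$, and let $m_j$ be the mean of $\langle\xi,v\rangle^j$ over $Z_x$. From the formula $e^{-N_x}=\int_0^\infty e^{-r}1_{rZ_x}\,dr$ we obtain
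$$
du(v)=(n+1)m_1,\qquad G(v,v)=(n+1)(n+2)m_2-(n+1)^2m_1^2 .
$$
Since $m_1^2\le m_2$, we get $G(v,v)\ge(n+1)m_2\ge du(v)^2/(n+1)$.

Clearly $m_2\le\|v\|_x^2$. If $\xi_0$ realizes the maximum in \eqref{eq:norm}, then $|\langle\xi,v\rangle|\ge\frac12\|v\|_x$ on the subset $\frac34\xi_0+\frac14Z_x$ of $Z_x$. Hence $m_2\ge4^{-n-1}\|v\|_x^2$, and the bounds on $G$ follow.

Finally, along a path which starts at $x$ and has length at most $R$ for the norms \eqref{eq:norm}, every ratio $\ell(y)/\ell(x)$ stays in $[e^{-R},e^R]$. These inequalities define a compact subset of $\Omega$, so $G$ is complete.
\end{proof}

\subsection{The Hodge theorem for convex domains}\hfill

Let $\theta_1,\dots,\theta_n$ be the dual coordinates on $V^*$, and let $(u^{jk})$ be the inverse of $(u_{jk})$. On $X=\Omega\times V^*$ consider the form and the metric
$$
\omega=\sum_j dx_j\wedge d\theta_j,\qquad
\sum_{j,k}u_{jk}\,dx_j\,dx_k+\sum_{j,k}u^{jk}\,d\theta_j\,d\theta_k .
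$$
They define a K\"ahler structure, with holomorphic coordinates $\partial u/\partial x_j+i\theta_j$. The group $V^*$ acts by translations, with momentum image $\Omega$.

Let $A^{p,q}$ be the space of real invariant forms
$$
\alpha=\sum_{|I|=p,\ |J|=q}f_{IJ}(x)\,dx_J\wedge d\theta_I .
$$
This bidegree is not the Hodge type on $X$. Identifying $d\theta_j$ with the basis vector $e_j\in V$, we also view $\alpha$ as a $q$-form on $\Omega$ with values in the constant bundle $\Lambda^pV$, whose fibre metric is induced by $G$. The differential $d$ maps $A^{p,q}$ to $A^{p,q+1}$. We use Lebesgue measure on $\Omega$, and write
$$
\|\alpha\|^2=\int_\Omega|\alpha|^2\,dx,\qquad \int f\,\frac{\omega^n}{n!}=\int_\Omega f\,dx .
$$

On any Riemannian manifold with a smooth measure and a flat bundle with a fibre metric, the \term{$L^2$ complex} consists of the square integrable forms whose distributional differential is square integrable. Its cohomology is the kernel of $d$ modulo the image of $d$, with no closure taken. Put $\Delta=dd^*+d^*d$.

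When the Riemannian metric is complete, there are compactly supported cut-off functions exhausting the manifold whose gradients tend uniformly to zero. This has two standard consequences (see \cite[Chapter VIII, \S3]{Demailly}). Compactly supported smooth forms are dense in $\Dom d\cap\Dom d^*$ for the graph norm, and every $L^2$ solution of $\Delta\alpha=0$ satisfies $d\alpha=d^*\alpha=0$.

\begin{definition}
Let $H^{p,q}(\Omega)$ be the cohomology of the $L^2$ complex associated with $A^{p,\bullet}$. Let $\cH^k(\Omega)$ be the Hilbert space of $L^2$ forms in $A^{k,k}$ with $\Delta\alpha=0$. Write $L=\omega\wedge\cdot\,$. For $2k\le n$, the \term{primitive part} $\cP^k(\Omega)$ is the kernel of $L^{n-2k+1}$ on $\cH^k(\Omega)$. Put
$$
h_k(\Omega)=\dim\cH^k(\Omega),\qquad g_k(\Omega)=\dim\cP^k(\Omega).
$$
These numbers may be infinite. For $n=0$ we have $\cH^0=\cP^0=\R$.
\end{definition}

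\begin{theorem}\label{thm:Hodge}
Let $\Omega\subset\R^n$ be a convex domain, and let $\lambda=1/(4n+4)$.
\begin{itemize}
\item[(i)] $H^{p,q}(\Omega)=0$ for $p\ne q$, and $H^{k,k}(\Omega)\cong\cH^k(\Omega)$. Every form $\alpha$ in $\Dom d\cap\Dom d^*$ which is orthogonal to all the $\cH^k$ satisfies
$$
\|d\alpha\|^2+\|d^*\alpha\|^2\ge\lambda\|\alpha\|^2 .
$$
\item[(ii)] The pairing $\int\alpha\wedge\beta$ identifies $\cH^{n-k}$ with the dual of $\cH^k$.
\item[(iii)] For $2k\le n$, the map $L^{n-2k}:\cH^k\to\cH^{n-k}$ is an isomorphism, and $\cH^k=\cP^k\oplus L\cH^{k-1}$.
\item[(iv)] For $2k\le n$ and $\alpha\in\cP^k$,
$$
(-1)^k\int\alpha\wedge\alpha\wedge\omega^{n-2k}=(n-2k)!\,\|\alpha\|^2 .
$$
\end{itemize}
\end{theorem}

We first prove a weighted estimate, using the second K\"ahler manifold. It gives (i), and the other assertions then follow from the K\"ahler geometry of $X$.

\subsection{The estimate from the tube domain}\hfill

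For $s\in\R$, let $\|\cdot\|_s$ and $d_s^*$ be the norm and the formal adjoint of $d$ for the measure $e^{-2su}dx$.

\begin{proposition}\label{prop:estimate}
Every compactly supported $\alpha\in A^{p,q}$ satisfies
\begin{align}
\|d\alpha\|_s^2+\|d_s^*\alpha\|_s^2&\ge2s(q-p)\|\alpha\|_s^2\qquad\text{for all }s\in\R,\label{eq:weighted}\\
\|d\alpha\|^2+\|d^*\alpha\|^2&\ge\lambda(q-p)^2\|\alpha\|^2.\label{eq:gap}
\end{align}
\end{proposition}

\begin{proof}
Let $Y=(\Omega+i\R^n)/i\mathbb{Z}^n$, with coordinates $z=x+iy$ and K\"ahler form
$$
\omega_Y=2i\partial\bar\partial u=\sum_{j,k}u_{jk}\,dx_j\wedge dy_k .
$$
Its volume element is $\det(u_{jk})\,dx\,dy$. Define a map $\Phi$ from $A^{p,q}$ to forms of type $(n-p,q)$ on $Y$ by
$$
\Phi(f\,dx_J\wedge d\theta_I)=2^{-(n-p+q)/2}f\,d\bar z_J\wedge\iota_{e_I}(dz_1\wedge\dots\wedge dz_n).
$$
Computing at a point in a $G$-orthonormal basis, in which $|dz_j|^2=2$, we find $|\Phi\alpha|^2=|\alpha|^2/\det(u_{jk})$. So $\Phi$ preserves $L^2$ norms, for any weight depending on $x$. Its complexification is onto the forms which do not depend on $y$. Since $\partial f/\partial\bar z_j=\frac12\partial f/\partial x_j$, we have
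$$
\bar\partial\,\Phi=2^{-1/2}\,\Phi\,d ,
$$
and the same relation holds between the adjoints.

Give the trivial line bundle on $Y$ the Hermitian metric $e^{-2su}$. Its curvature form is $i\Theta=s\omega_Y$. The Bochner--Kodaira--Nakano inequality \cite[Chapter VII, \S2]{Demailly} says that compactly supported forms $\beta$ satisfy
$$
\|\bar\partial\beta\|^2+\|\bar\partial^*\beta\|^2\ge\langle[i\Theta,\Lambda_Y]\beta,\beta\rangle ,
$$
where $\Lambda_Y$ is the adjoint of $\omega_Y\wedge\cdot\,$. On forms of total degree $n-p+q$, the commutator is multiplication by $s(q-p)$. Taking $\beta=\Phi\alpha$ gives \eqref{eq:weighted}.

Now apply \eqref{eq:weighted} to $e^{su}\alpha$. With $B=du\wedge\cdot+\iota_{\nabla u}$, it reads
$$
\|(d+d^*+sB)\alpha\|^2\ge2s(q-p)\|\alpha\|^2 .
$$
The operator $B$ is symmetric, and $B^2=|du|^2\le n+1$ by Lemma \ref{lem:metric}. For $s=(q-p)/(2n+2)$, the triangle inequality gives
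$$
\|(d+d^*)\alpha\|\ge\Big(\frac{|q-p|}{\sqrt{n+1}}-\frac{|q-p|}{2\sqrt{n+1}}\Big)\|\alpha\| .
$$
This is \eqref{eq:gap}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Hodge}}\hfill

By completeness, \eqref{eq:gap} holds on $\Dom d\cap\Dom d^*$. So in every bidegree with $p\ne q$ the Laplacian is bounded below by $\lambda$. In such a bidegree there is no cohomology and no non-zero $L^2$ harmonic form.

Each differential in the complex has its source or its target off the diagonal $p=q$. Hence either it or its adjoint is bounded below by $\sqrt\lambda$ on the orthogonal complement of its kernel. By the polar decomposition, the same then holds for both. Thus all ranges are closed, and the $L^2$ forms of bidegree $(k,k)$ decompose orthogonally as
$$
\cH^k\oplus\operatorname{im}d\oplus\operatorname{im}d^* .
$$
On the second summand $d=0$ and $d^*$ is bounded below by $\sqrt\lambda$. On the third the roles are exchanged. This proves (i).

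The volume element of $X$ is $dx\,d\theta$. So $\Delta$ is the restriction to invariant forms of the Hodge Laplacian of $X$. By the K\"ahler identities \cite[Chapter VI, \S6]{Demailly}, it commutes with $L$, with its adjoint $L^*$, with the Hodge star, and with the decomposition into Hodge types. These pointwise operators are uniformly bounded, so they preserve $L^2$ harmonic forms.

The star maps $\cH^k$ isometrically onto $\cH^{n-k}$, which gives (ii). The pointwise inverse of $L^{n-2k}$ on $2k$-forms and the projections of the Lefschetz decomposition are universal polynomials in $L$ and $L^*$, which gives (iii).

Let $\mathcal{J}$ be the derivation of the exterior algebra induced by the complex structure of $X$. It multiplies forms of Hodge type $(a,b)$ by $i(a-b)$. Since the complex structure exchanges the span of the $dx_j$ with that of the $d\theta_j$, it maps $A^{k,k}$ to $A^{k+1,k-1}\oplus A^{k-1,k+1}$. For $\alpha\in\cH^k$, the form $\mathcal{J}\alpha$ is $L^2$ harmonic and off the diagonal, so it vanishes. Thus $\alpha$ has Hodge type $(k,k)$. If it is primitive, Weil's formula gives
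$$
*\alpha=\frac{(-1)^k}{(n-2k)!}\,\omega^{n-2k}\wedge\alpha ,
$$
and (iv) follows. \hfill$\square$

\section{Convex bodies and polytopes}\label{sec:bodies}

\subsection{Semicontinuity}\hfill

Harmonic forms usually disappear under perturbation, by turning into eigenforms with small eigenvalues. The uniform gap rules this out.

\begin{theorem}\label{thm:lsc}
If convex bodies $K_j\subset\R^n$ converge to a convex body $K$ in the Hausdorff metric, then
$$
g_k(K)\le\liminf_{j\to\infty}g_k(K_j)\qquad\text{for all }k\le n/2 .
$$
\end{theorem}

\begin{proof}
Let $\mathcal{W}\subset\cP^k(K)$ be a finite-dimensional subspace. For a cut-off function $\chi$ with compact support in $\inte K$ and for $\alpha\in\mathcal{W}$, we have $|(d+d^*)(\chi\alpha)|=|d\chi|\,|\alpha|$. By completeness we can choose $\chi$ so that $\dim\chi\mathcal{W}=\dim\mathcal{W}$ and
\begin{equation}\label{eq:small}
\|d\beta\|^2+\|d^*\beta\|^2<\lambda\|\beta\|^2\qquad\text{for }0\ne\beta\in\chi\mathcal{W}.
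\end{equation}
For large $j$ the support of $\chi$ lies in $\inte K_j$, and on it the metrics of the $K_j$ converge smoothly to that of $K$. So for large $j$, the inequality \eqref{eq:small} also holds for the metric of $K_j$. By Theorem \ref{thm:Hodge}(i), the orthogonal projection $\Pi_j$ onto the harmonic forms of $K_j$ is then injective on $\chi\mathcal{W}$.

The form $\omega$ does not depend on the body, and $L^{n-2k+1}$ annihilates $\chi\mathcal{W}$. The projection $\Pi_j$ commutes with $L$, because both $L$ and its adjoint preserve harmonic forms. Hence $\Pi_j(\chi\mathcal{W})\subset\cP^k(K_j)$, and $g_k(K_j)\ge\dim\mathcal{W}$.
\end{proof}

Below, $\asymp$ means that two quantities have a ratio bounded above and below by positive constants.

\begin{example}\label{ex:smooth}
Let $n\ge2$, and suppose that $\partial K$ is smooth with positive Gauss curvature. Then $h_k(K)=\infty$ for $0<k<n$. By hard Lefschetz it suffices to treat $k=1$.

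For $x$ near $\partial K$, let $\delta$ be the distance to the nearest boundary point and $\nu$ the outer unit normal there. Then
$$
\|v\|_x\asymp|\langle v,\nu\rangle|/\delta+|v|/\sqrt\delta .
$$
Given a smooth $1$-homogeneous function $f$ on $\R^n\setminus0$, choose $w\in A^{1,0}$ equal to $\nabla f(\nu)$ near the boundary. There the derivative of $w$ takes values in $\nu^\perp$, so the closed form $dw$ is bounded. If its class in $H^{1,1}(K)$ vanishes, then $w-v$ is square integrable for some constant vector $v$. Its normal component is $f(\nu)-\langle v,\nu\rangle$, and $\delta^{-2}$ is not integrable, so $f$ is linear. Thus $H^{1,1}(K)$ contains a copy of $C^\infty(S^{n-1})$ modulo linear functions.
\end{example}

\subsection{The link of a cone}\hfill

Let $W$ be a vector space of dimension $c\ge1$, and let $\ell$ be a non-zero linear form on $W$. Let $Q$ be a convex body in the hyperplane $\{\ell=1\}$, and $C$ the open cone over $\inte Q$. We write $\|\cdot\|^C$ and $\|\cdot\|^Q$ for their norms \eqref{eq:norm}.

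For $z\in\inte Q$ we have $\|z\|^C_z=1$ and $|\ell(v)|\le\|v\|_z^C$, and the two norms agree on $\ker\ell$. So, uniformly in $z$,
\begin{equation}\label{eq:split}
\|bz+v\|_z^C\asymp|b|+\|v\|_z^Q\qquad(b\in\R,\ v\in\ker\ell).
\end{equation}

The \term{link complex} $E^a(Q)$ is the $L^2$ complex of forms on $\inte Q$ with values in the constant bundle $\Lambda^aW$. The base carries the metric of $Q$ and Lebesgue measure, and the fibre at $z$ carries the metric of $C$.

\begin{lemma}\label{lem:link}
The cohomology of $E^a(Q)$ consists of the kernel of
$$
L:\cH^{a-1}(Q)\to\cH^a(Q)
$$
in degree $a-1$, and of its cokernel in degree $a$. In particular it is $\cP^a(Q)$, placed in degree $a$, if $2a<c$, and it vanishes if $2a=c$.
\end{lemma}

\begin{proof}
Regard $z$ as a $W$-valued function on $Q$, so that $dz$ is the form $\omega$ of $Q$. A $q$-form with values in $\Lambda^aW$ can be written uniquely as $\beta+z\wedge\gamma$, where $\beta$ and $\gamma$ are forms on $Q$ of bidegrees $(a,q)$ and $(a-1,q)$. By \eqref{eq:split}, its norm is comparable to $\|\beta\|+\|\gamma\|$. Moreover
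$$
d(\beta+z\wedge\gamma)=d\beta+L\gamma-z\wedge d\gamma .
$$
As $L$ is bounded, $E^a(Q)$ is the mapping cone of $L$ between two $L^2$ complexes of $Q$. The first assertion follows from the long exact sequence and Theorem \ref{thm:Hodge}(i). The second follows from Theorem \ref{thm:Hodge}(iii), since $\dim Q=c-1$.
\end{proof}

\begin{corollary}\label{cor:proj}
Projectively equivalent convex bodies have the same numbers $g_k$.
\end{corollary}

\begin{proof}
Up to affine isomorphism, the bodies are two compact sections $Q$ and $Q'$ of one cone. Radial projection from $Q$ to $Q'$ multiplies points by a factor bounded above and below. So it changes the measure and the fibre metric by bounded factors. The same holds for the base metric, which by \eqref{eq:split} is comparable to the quotient norm on $W/\R z$. Hence $E^k(Q)\cong E^k(Q')$, and Lemma \ref{lem:link} applies.
\end{proof}

\subsection{The toric $h$-vector}\hfill

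Stanley's polynomials \cite{Stanley} of an $n$-dimensional polytope $R$ are defined recursively by $g^{\St}(\emptyset;t)=1$ and
\begin{gather*}
h^{\St}(R;t)=\sum_k h_k^{\St}(R)\,t^k=\sum_{F\subsetneq R}g^{\St}(F;t)\,(t-1)^{n-1-\dim F},\\
g^{\St}(R;t)=\sum_{k\le n/2}g_k^{\St}(R)\,t^k,\qquad g_k^{\St}=h_k^{\St}-h_{k-1}^{\St}.
\end{gather*}
The sum over faces includes the empty face. We write $P^*$ for the polar of a polytope $P$ with respect to an interior point.

\begin{theorem}\label{thm:polytope}
For every convex polytope $P$, we have $h_k(P)=h_k^{\St}(P^*)$ and $g_k(P)=g_k^{\St}(P^*)$.
\end{theorem}

We will use a standard form of the K\"unneth theorem (compare \cite{Zucker}).

\begin{lemma}\label{lem:Kunneth}
Let $Z$ and $Z'$ be Riemannian manifolds with smooth measures and flat bundles with fibre metrics. If the $L^2$ cohomology of $Z'$ is finite-dimensional, then the exterior product induces an isomorphism
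$$
H_{(2)}(Z)\otimes H_{(2)}(Z')\cong H_{(2)}(Z\times Z').
$$
\end{lemma}

\begin{proof}
Finite-dimensionality implies that $d$ has closed range on $Z'$. Let $\Pi$ be the harmonic projection on $Z'$, and put $T=d^*\Delta^{-1}(1-\Pi)$. Then $T$ is bounded and $dT+Td=1-\Pi$.

Let $T$ and $\Pi$ act along the second factor of $Z\times Z'$, with the usual sign. They preserve $\Dom d$, and the identity persists. Indeed, a distributional differential can be tested on products $\varphi\wedge\psi$ of compactly supported smooth forms, and by closure one may allow any $\psi\in\Dom d^*$. That domain is preserved by $\Pi$ and $T^*$, and $d^*T^*+T^*d^*=1-\Pi$ on it.

So the complex of the product is homotopy equivalent to the complex of $Z$ tensored with the harmonic forms of $Z'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polytope}]
We use induction on $n=\dim P$, the case $n=0$ being clear. Fix $p$. Let $\cL^\bullet$ be the complex of sheaves on the compact space $P$ whose sections over an open set $U$ are the forms $\alpha$ of bidegree $(p,\bullet)$ on $U\cap\inte P$ such that $\alpha$ and $d\alpha$ are square integrable near every point of $U$.

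Smooth functions on $V$ have bounded differentials for $G$, because $\|v\|_x\ge|v|/\operatorname{diam}P$. So these sheaves are fine, and the hypercohomology of $\cL^\bullet$ is $H^{p,\bullet}(P)$. We compute the cohomology of the stalks. At an interior point it is $\Lambda^pV$, in degree $0$.

Let $F$ be a face of dimension $m$ and codimension $c\ge1$, and place the origin in its relative interior. Write $V=V_F\oplus W$, where $V_F$ is the span of $F$. Near the origin, $P$ coincides with $V_F\times\overline C$ for an open polyhedral cone $C\subset W$ containing no line. Choose a linear form $\ell$ on $W$ which is positive on $\overline C\setminus0$. The section $Q_F=\overline C\cap\{\ell=1\}$ is a polytope of dimension $c-1$. Its polar has the combinatorial type of the face of $P^*$ dual to $F$.

The origin has a basis of neighbourhoods
$$
U=I^m\times\{w\in\overline C\mid\ell(w)<e^{-t_0}\},
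$$
where $I$ is a short open interval and $t_0$ is large. We apply \eqref{eq:norm} on $U$. The facets containing $F$ contribute the norm of $C$, and the other facets contribute at most a constant times the Euclidean norm. So the metric of $P$ is comparable on $U$ to the product of the Euclidean metric of $V_F$ and the metric of $C$.

Write $w=e^{-t}z$, with $t>t_0$ and $z\in\inte Q_F$. By \eqref{eq:split} and homogeneity, the metric of $C$ is comparable to the product of $dt^2$ and the metric of $Q_F$. The norm on $\Lambda^aW$ at $w$ is $e^{at}$ times the norm at $z$, and Lebesgue measure on $W$ is proportional to $e^{-ct}dt\,dz$. Decompose
$$
\Lambda^pV=\bigoplus_a\Lambda^{p-a}V_F\otimes\Lambda^aW .
$$
Up to equivalent norms, the $a$-th summand of the $L^2$ complex of $U\cap\inte P$ is then $\Lambda^{p-a}V_F$ tensored with the $L^2$ complex of the product
$$
I^m\times\big((t_0,\infty),\,e^{(2a-c)t}dt\big)\times\inte Q_F ,
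$$
whose last factor carries the complex $E^a(Q_F)$.

By induction and Lemma \ref{lem:link}, $E^a(Q_F)$ has finite-dimensional cohomology, so Lemma \ref{lem:Kunneth} applies. Put $\kappa=2a-c$. If $\kappa=0$, then $E^a(Q_F)$ is acyclic and the summand contributes nothing.

If $\kappa\ne0$, the half-line has no $L^2$ cohomology in degree $1$. A primitive of $f\,dt$ is $\int_{t_0}^tf$ for $\kappa<0$, and $-\int_t^\infty f$ for $\kappa>0$. After multiplication by $e^{\kappa t/2}$ these operators are convolutions with integrable exponentials, so they are bounded. In degree $0$, the half-line has cohomology $\R$ for $\kappa<0$ and none for $\kappa>0$. Each interval $I$ contributes $\R$ in degree $0$.

By Lemmas \ref{lem:link} and \ref{lem:Kunneth}, the $L^2$ cohomology of $U\cap\inte P$ in degree $a$ is therefore
\begin{equation}\label{eq:stalk}
\Lambda^{p-a}V_F\otimes\cP^a(Q_F)\quad\text{if }2a<c,\qquad 0\quad\text{otherwise}.
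\end{equation}
The classes are represented by forms pulled back from $Q_F$. So restriction to a smaller neighbourhood of the same kind, centred at any point of $F\cap U$, is an isomorphism. Thus the cohomology sheaves of $\cL^\bullet$ are locally constant on the relative interior of $F$, with stalks \eqref{eq:stalk}.

Filter $P$ by its skeleta. An open $m$-cell has one-dimensional compactly supported cohomology, in degree $m$. It follows that $H^{p,\bullet}(P)$ is finite-dimensional. By Theorem \ref{thm:Hodge}(i), its Euler characteristic is
$$
(-1)^ph_p(P)=\sum_{F\ne\emptyset}(-1)^{\dim F}\sum_a(-1)^a\binom{\dim F}{p-a}g_a(Q_F).
$$
Here $g_a(Q_F)=0$ for $2a>\dim Q_F$ when $F\ne P$. For $F=P$ we put $g_0(Q_P)=1$ and $g_a(Q_P)=0$ for $a>0$. Equivalently,
$$
\sum_ph_p(P)\,t^p=\sum_{F\ne\emptyset}(t-1)^{\dim F}\sum_ag_a(Q_F)\,t^a .
$$
By induction, the right-hand side is $h^{\St}(P^*;t)$. Finally $g_k=h_k-h_{k-1}$ by Theorem \ref{thm:Hodge}(iii).
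\end{proof}

\begin{corollary}\label{cor:lsc}
For every $n$-dimensional polytope $R\subset\R^n$ there is an $\varepsilon>0$ such that every polytope $R'\subset\R^n$ within Hausdorff distance $\varepsilon$ of $R$, with any number of vertices, satisfies $g_k^{\St}(R')\ge g_k^{\St}(R)$ for all $k\le n/2$.
\end{corollary}

\begin{proof}
Polarity about an interior point of $R$ is continuous at $R$. Apply Theorems \ref{thm:lsc} and \ref{thm:polytope} to the polars.
\end{proof}

\section{Convex projective manifolds}\label{sec:projective}

\subsection{The Singer conjecture}\hfill

In this section $c=n+1$ and $W=\R^c$. An open subset of $\R P^n$ is \term{properly convex} if it is the projectivization $\mathbb{P}C$ of an open convex cone $C\subset W$ containing no line. A \term{properly convex projective manifold} is a quotient $M=\mathbb{P}C/\Gamma$ by a group of projective transformations acting freely and properly discontinuously. Such a manifold is aspherical.

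When $M$ is closed, its \term{$L^2$-Betti number} $b_q^{(2)}(M)$ is the von Neumann $\Gamma$-dimension of the space of $L^2$ harmonic $q$-forms on the universal cover.

\begin{theorem}\label{thm:Singer}
Let $M$ be a closed properly convex projective manifold of dimension $n$. Then
$$
b_q^{(2)}(M)=0\qquad\text{for all }q\ne n/2 .
$$
If $n$ is even, then $(-1)^{n/2}\chi(M)=b^{(2)}_{n/2}(M)\ge0$.
\end{theorem}

We first prove a vanishing theorem with coefficients in $\Lambda^pW$, valid for every cone. It is a projectively invariant counterpart of Lemma \ref{lem:link}. The coefficients are removed afterwards.

\subsection{A vanishing theorem on the characteristic hypersurface}\hfill

Let $u$ and $G$ be the function and the metric of the convex domain $C$. A change of variables gives
$$
u(Ax)=u(x)-\log|\det A|
$$
for every linear automorphism $A$ of $C$. In particular $u(e^tx)=u(x)-ct$. So the hypersurface $S=\{u=0\}$ is diffeomorphic to $\mathbb{P}C$, and $(t,z)\mapsto e^tz$ identifies $\R\times S$ with $C$.

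Differentiating $du_x(x)=-c$ gives $G_x(x,\cdot)=-du_x$. Since dilations are isometries, it follows that
$$
G=c\,dt^2+G_S ,
$$
where $G_S$ is a complete metric on $S$. Lebesgue measure has the form $e^{ct}dt\,d\mu(z)$ for a smooth measure $\mu$ on $S$. The norm on $\Lambda^pW$ at $e^tz$ is $e^{-pt}$ times the norm at $z$.

We consider forms on $S$ with values in the constant bundle $\Lambda^pW$, using the metric $G_S$, the measure $\mu$ and the fibre metric induced by $G$. All these data are invariant under the automorphisms of $C$ of determinant $\pm1$.

\begin{proposition}\label{prop:cone}
Let $\gamma$ be a compactly supported smooth $q$-form on $S$ with values in $\Lambda^pW$. For both $j=q$ and $j=q+1$,
\begin{equation}\label{eq:cone}
\|d\gamma\|^2+\|d^*\gamma\|^2\ge\frac{(j-p)(j+p-c)}{c}\,\|\gamma\|^2 .
\end{equation}
Consequently, for $p=\lfloor c/2\rfloor$, we have $H^q_{(2)}(S;\Lambda^pW)=0$ for all $q\ne n/2$.
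\end{proposition}

\begin{proof}
We apply \eqref{eq:weighted} on $C$ with $2s=(2j-c)/c$. The fibre metric, Lebesgue measure and the factor $e^{-2su}$ together contribute the weight $e^{\sigma t}$, where
$$
\sigma=-2p+c+2sc=2(j-p).
$$
Let $0\ne\varphi\in C_c^\infty(\R)$ and $f=e^{-\sigma t/2}\varphi$. Define $\alpha\in A^{p,j}$ by $\alpha=f\gamma$ if $j=q$, and by $\alpha=f\,dt\wedge\gamma$ if $j=q+1$. In the first case
$$
d\alpha=f'dt\wedge\gamma+f\,d\gamma,\qquad d_s^*\alpha=f\,d^*\gamma .
$$
In the second case
$$
d\alpha=-f\,dt\wedge d\gamma,\qquad d_s^*\alpha=-c^{-1}(f'+\sigma f)\gamma-f\,dt\wedge d^*\gamma .
$$
Terms with and without $dt$ are orthogonal, $|dt|^2=1/c$, and $\int\varphi\varphi'=0$. So in both cases, for $\gamma\ne0$,
$$
\frac{\|d\alpha\|_s^2+\|d_s^*\alpha\|_s^2}{\|\alpha\|_s^2}
=\frac{\|d\gamma\|^2+\|d^*\gamma\|^2}{\|\gamma\|^2}
+\frac1c\Big(\frac{\sigma^2}{4}+\frac{\int\varphi'^2}{\int\varphi^2}\Big).
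$$
By \eqref{eq:weighted}, the left-hand side is at least $(2j-c)(j-p)/c$. The ratio $\int\varphi'^2/\int\varphi^2$ can be made arbitrarily small, and $\sigma^2/4=(j-p)^2$. This gives \eqref{eq:cone}.

Now let $p=\lfloor c/2\rfloor$. The constant in \eqref{eq:cone} is positive if $j<p$ or $j>c-p$. If $n$ is odd, then $c-p=p$, and at least one of $q$ and $q+1$ differs from $p$. If $n$ is even, then $p=n/2$ and $c-p=p+1$. In that case we take $j=q$ for $q<p$, and $j=q+1$ for $q>p$. By completeness, the Laplacian has a positive lower bound in every degree $q\ne n/2$, so the cohomology vanishes there.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Singer}}\hfill

For a matrix $A$ over $\mathbb{C}\Gamma$, let $\rk_\Gamma A$ be the von Neumann dimension of the closure of the image of the induced operator between powers of $\ell^2\Gamma$. Given a representation $\rho:\Gamma\to GL_r(\mathbb{C})$, let $A^\rho$ be the matrix obtained by replacing each group element $\tau$ with the $r\times r$ block $\rho(\tau)\tau$. We use the following answer to a question of L\"uck.

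\begin{theorem}[Boschheidgen--Jaikin-Zapirain \cite{BJ}]\label{thm:BJ}
If $\Gamma$ is sofic, then $\rk_\Gamma A^\rho=r\cdot\rk_\Gamma A$ for all $A$ and $\rho$.
\end{theorem}

Each element of $\Gamma$ has a unique linear lift which preserves $C$ and has determinant $\pm1$. So $\Gamma\subset GL(W)$ and $M=S/\Gamma$. Being finitely generated and linear, $\Gamma$ is residually finite by Malcev's theorem, and hence sofic. Let $\rho$ be its representation on $E=\Lambda^pW\otimes\mathbb{C}$, where $p=\lfloor c/2\rfloor$, and let $r=\dim E$.

The $L^2$ complex of $S$ with values in $E$ is the complex of global sections of a complex of fine sheaves on $M$. Over a small ball in $M$, the $L^2$ complex of its preimage is the Hilbert tensor product of $\ell^2\Gamma$ with the $L^2$ complex of the ball. By the Poincar\'e lemma, these sheaves resolve the local system $\ell^2\Gamma\otimes E$. Therefore $H_{(2)}^\bullet(S;E)$ can be computed from a finite triangulation of $M$.

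Let $m_q$ be the number of $q$-simplices, and let $A_q$ be the matrix over $\mathbb{Z}\Gamma$ of the coboundary from degree $q$ to degree $q+1$. The cochain complex with coefficients in $\ell^2\Gamma\otimes E$ has terms $(\ell^2\Gamma)^{rm_q}$ and differentials $A_q^\rho$. By Proposition \ref{prop:cone}, it is exact in every degree $q\ne n/2$. For these $q$,
$$
rm_q=\rk_\Gamma A_q^\rho+\rk_\Gamma A_{q-1}^\rho .
$$
By Theorem \ref{thm:BJ} and the cellular description of $L^2$-Betti numbers \cite[Chapter 1]{Luck}, we conclude that
$$
b_q^{(2)}(M)=m_q-\rk_\Gamma A_q-\rk_\Gamma A_{q-1}=0 .
$$
The last assertion follows from the formula $\chi(M)=\sum_q(-1)^qb_q^{(2)}(M)$. \hfill$\square$

\section{Some final remarks}\label{sec:remarks}

\begin{remark}
Let $P$ be the momentum polytope of a presymplectic toric manifold in the sense of \cite{RZ}, viewed in its affine span. Over the interior of $P$, the torus-invariant forms which are basic for the kernel foliation are exactly the forms in $\bigoplus A^{p,q}$. This description involves neither a framing nor a lattice, which is why it extends to all convex sets. The $L^2$ condition takes the place of a compactification.
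\end{remark}

\begin{remark}
Theorems \ref{thm:Hodge} and \ref{thm:polytope} give an analytic proof of Karu's inequalities $g_k^{\St}\ge0$ which does not pass through simple polytopes. We have compared only dimensions, and have not constructed a canonical isomorphism with the combinatorial intersection cohomology of \cite{BBFK,BL}.
\end{remark}

\begin{remark}
The sign of the Euler characteristic does not depend on Theorem \ref{thm:BJ}. For even $n$, the twisted complex above is exact outside degree $n/2$, so
$$
(-1)^{n/2}\binom{n+1}{n/2}\chi(M)=\dim_\Gamma H_{(2)}^{n/2}(S;\Lambda^{n/2}W).
$$
By Lemma \ref{lem:link}, the cohomology with the same degree and coefficients on a compact flat section $Q$ of the cone has dimension $g_{n/2}(Q)$. Thus the Hopf--Thurston inequality is an equivariant analogue of the inequality $g_{n/2}\ge0$ for polytopes.
\end{remark}

\begin{remark}
By Selberg's lemma, Theorem \ref{thm:Singer} extends to closed properly convex projective orbifolds, with the orbifold Euler characteristic. The case $\chi(M)=0$ occurs, for instance for tori covered by a simplex. We do not know whether $\chi(M)\ne0$ whenever $n$ is even and $\mathbb{P}C$ is strictly convex. Nor do we know whether every convex body with $h_1<\infty$ is a polytope.
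\end{remark}

\end{document}
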